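\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\id}{{\rm id}}
\newcommand{\dist}{{\rm dist}}
\newcommand{\Int}{{\rm int}\,}
\newcommand{\SL}{{\rm SL}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Non-computable Julia sets of H\'enon maps]{Non-computable Julia sets of H\'enon maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\setcounter{tocdepth}{1}

\begin{abstract}
We prove that for every computable number $0<\delta<1$ there is a H\'enon map of $\C^2$, with Jacobian $\delta$ and computable real coefficients, for which none of the sets $K^+$, $J^+$, $K$, $J$, $J^*$ is computable. In particular the theorem of Braverman and Yampolsky, by which the filled Julia set of a polynomial is always computable, does not extend to polynomial automorphisms of $\C^2$. We also show that a H\'enon map can carry out an arbitrary computation on open sets of initial conditions, inside a bounded region.
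\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We first recall what is known on the computability of Julia sets in one variable. A real or complex number is {\sl computable} if an algorithm produces rational approximations of it with any required precision. A function is computable if an algorithm approximates its value with any required precision, given access to arbitrarily good approximations of the argument. A nonempty closed set $S\subset\C^k$ is computable if the function $\dist(\cdot,S)$ is. For a compact set this means that a single program can draw $S$ at every resolution.

Let $q$ be a polynomial of degree at least two, let $K_q\subset\C$ be the set of points with bounded orbit, and let $J_q\doteq\partial K_q$. The following theorem is due to Braverman and Yampolsky, and its second part to Binder, Braverman and Yampolsky.

\begin{theorem}[\cite{BBY}\cite{BY}]\label{onevariable}
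Let $q$ have computable coefficients.
\begin{itemize}
\item[i)] The filled Julia set $K_q$ is computable.
\item[ii)] If $q$ has no Siegel disc, then $J_q$ is computable.
\end{itemize}
On the other hand, there is a computable $c\in\C$ such that the Julia set of $z^2+c$ is not computable.
\end{theorem}

Parts i) and ii) rely on Sullivan's theorem \cite{Sullivan} that there are no wandering domains, and on the finiteness of the number of non-repelling cycles. Together these allow one to describe the Fatou set by a finite amount of data.

In two variables the invertible counterparts of polynomials are the {\sl H\'enon maps}
\begin{equation}\label{henon}
f_p(u,v)=(p(u)-\delta v,\,u),
\end{equation}
where $p$ is a polynomial of degree at least two and $\delta\neq0$ is the Jacobian determinant. We refer to \cite{FM}\cite{BS}\cite{BLS} for their basic theory. Let $K^+$ and $K^-$ be the closed sets of points with bounded forward and bounded backward orbit, and set
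$$J^\pm\doteq\partial K^\pm,\qquad K\doteq K^+\cap K^-,\qquad J\doteq J^+\cap J^-.$$
The closure $J^*$ of the set of saddle periodic points is contained in $J$, and it is the support of the measure of maximal entropy. The forward iterates tend to infinity outside $K^+$ and are locally uniformly bounded on $K^+$. By a {\sl Fatou component} we mean a connected component of $\Int K^+$.

Sullivan's theorem fails in this setting, as shown by Berger and Biebler.

\begin{theorem}[\cite{BB}]\label{wandering}
There exists a real polynomial automorphism of $\C^2$ with a wandering Fatou component.
\end{theorem}

Thus the proof of Theorem \ref{onevariable} does not carry over to H\'enon maps. This does not decide whether its conclusion does, since the presence of a wandering component is not in itself an obstacle to drawing $K^+$. We are not aware of any earlier example of a H\'enon map with computable coefficients whose Julia set or filled Julia set is not computable.

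In this paper we obtain such examples by making a H\'enon map run a program. A {\sl Fractran program} is a finite list of positive fractions. It acts on a positive integer by multiplying it by the first fraction in the list for which the product is an integer, and it {\sl stops} when there is no such fraction. Conway showed that these programs simulate all register machines, which gives the following.

\begin{theorem}[\cite{Conway72}\cite{Conway87}]\label{conway}
There is a Fractran program for which no algorithm decides, given $n\geq1$, whether the program started at $n$ eventually stops.
\end{theorem}

Machines have been simulated by smooth and by piecewise affine maps of the plane \cite{Moore91}\cite{KCG}. They have also been simulated by transcendental analytic maps, by Koiran and Moore \cite{KM}, who likewise pass through Conway's functions, and by Gra\c ca and Zhong \cite{GZ}, who obtain a non-computable basin of attraction. In these two analytic examples the state of the machine is a large integer coordinate, so the orbits are unbounded (see \cite{Moore98} for Moore's conjecture on compact phase spaces). To affect the set $K^+$ the computation has to take place in a bounded region.

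We store an integer $s$ as the distance $\delta^s$ from the stable manifold of a saddle point $P$ with unstable multiplier $\delta^{-\ell}$. The place where the orbit leaves $P$ then depends on the residue of $s$ modulo $\ell$, and this selects the instruction. Each instruction is carried out along an orbit of high order tangency between the unstable manifold of $P$ and the stable manifold of a second saddle $Q$. The passage near $Q$ is very slow. It erases the errors in the stable direction, after which the orbit returns to $P$. Chains of small boxes which follow tangencies go back to Colli and Vargas \cite{CV} and are the basis of Theorem \ref{wandering}. Relations among multipliers and transition maps at a tangency appear in \cite{Palis} as moduli, and in \cite{MMS} as a source of infinitely many sinks.

The main point is that all the steps of all the computations depend on only finitely many equations. These concern the jets of the transition maps, read in charts where
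\begin{equation}\label{normalintro}
f_p(x,y)=(\mu x,\lambda y)+O(|xy|^r).
\end{equation}
Both saddles are resonant, so we cannot expect to linearize them, and we obtain (\ref{normalintro}) by applying the Poincar\'e--Dulac method only to the monomials which are far from the resonances. We then solve the equations for a piecewise polynomial function $p$, and show that the solution persists when $p$ is replaced by a polynomial.

Our main result is the following.

\begin{theorem}\label{main}
Let $0<\delta<1$ be computable. There exists a polynomial $p$ with computable real coefficients such that none of the sets $K^+$, $J^+$, $K$, $J$, $J^*$ of the H\'enon map (\ref{henon}) is computable.
\end{theorem}

The same construction gives a simulation theorem.

\begin{theorem}\label{simulation}
Let $0<\delta<1$ be computable, and fix a Fractran program. There exist a polynomial $p$ with computable real coefficients, a compact set $Z\subset\C^2$, and balls $B_n\subset Z$ centered in $\R^2$, whose centers and radii can be computed from $n$, with the following properties.
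\begin{itemize}
\item[i)] If the program started at $n$ stops, then every point of $B_n$ tends to infinity under $f_p$.
\item[ii)] Otherwise the forward orbit of $B_n$ stays in $Z$, and $B_n$ is contained in a wandering Fatou component.
\end{itemize}
\end{theorem}

We do not estimate the degree of $p$, and we do not know whether its coefficients can be taken algebraic. The conservative case $\delta=1$ is not covered by our method.

\section{Poincar\'e--Dulac method along the separatrices}\label{local}

From now on $0<\delta<1$ is fixed, and we use the notation (\ref{henon}) for an arbitrary holomorphic function $p$. We denote by $|\cdot|$ the maximum norm of $\C^2$, and by $\Delta_a$ the closed bidisc of radius $a$ centered at the origin.

\begin{definition}\label{chart}
Let $P$ be a fixed point of a H\'enon map $f$ with multipliers $\mu>1$ and $\lambda=\delta/\mu$. Set $L(x,y)\doteq(\mu x,\lambda y)$, and let $r\geq2$ be an integer. A {\sl chart of order $r$} at $P$ is a univalent mapping $\Phi$, defined on a neighborhood of $\Delta_4$, such that $\Phi(0)=P$, the image of $\Phi$ contains $f(\Phi(\Delta_4))$, and
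\begin{equation}\label{normal}
\Phi^{-1}\circ f\circ\Phi(x,y)=L(x,y)+O(|xy|^r),\quad (x,y)\in\Delta_4.
\end{equation}
\end{definition}

Such a chart sends $\Delta_4\cap\{y=0\}$ into the unstable manifold $W^u(P)$, and $\Delta_4\cap\{x=0\}$ into the stable manifold $W^s(P)$. It describes arbitrarily long passages near $P$ with a small relative error.

\begin{lemma}\label{passage}
Let $\Phi$ be a chart of order $r$. Let $m\geq0$, and assume that $|\mu^mx_0|\leq2$ and $|y_0|\leq2$. If $|x_0|$ is smaller than a positive constant depending only on $f$ and $\Phi$, then for $0\leq k\leq m$ one has $f^k(\Phi(x_0,y_0))=\Phi(x_k,y_k)$, where $(x_k,y_k)\in\Delta_4$ and
$$x_k=\mu^kx_0\left(1+O(|x_0|^{r-1})\right),\qquad y_k=\lambda^ky_0\left(1+O(|x_0|^{r-1})\right).$$
The implied constants do not depend on $k$, $m$, $y_0$.
\end{lemma}
\begin{proof}
We argue by induction on $k$. Assume that $|x_j|\leq2|\mu^jx_0|$ and $|y_j|\leq2|\lambda^jy_0|$ for all $j<k$. Then $(x_j,y_j)\in\Delta_4$ and $|x_jy_j|\leq8\delta^j|x_0|$. By (\ref{normal}) the numbers $x_{j+1}$ and $y_{j+1}$ are obtained from $\mu x_j$ and $\lambda y_j$ by multiplying them by factors of the form $1+O(\delta^j|x_0|^{r-1})$. Since $\sum_j\delta^j<\infty$, the products of these factors are $1+O(|x_0|^{r-1})$, uniformly in $k$. For small $|x_0|$ they have modulus at most $2$, so the induction continues.
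\end{proof}

For $c\in\R$ and $\mu>1$ set $\lambda\doteq\delta/\mu$ and
$$l_{c,\mu}(u)\doteq(1+\delta)c+(\mu+\lambda)(u-c).$$
If $p=l_{c,\mu}$, then $f_p$ is affine and $f_p\circ\Xi=\Xi\circ L$, where
\begin{equation}\label{affinechart}
\Xi(x,y)\doteq\left(c+x-y,\ c+\frac x\mu-\frac y\lambda\right).
\end{equation}
The next proposition gives charts for perturbations of this map. It is a finite order, holomorphic relative of Sternberg's theorem \cite{Sternberg}. In the proof we split the nonlinear terms into a stable, an unstable and a remaining part, and solve the homological equation on the first two. For contractions this splitting is used in \cite[Section 3]{Arosio}.

\begin{proposition}\label{PD}
Let $\mu>1$ and $r\geq2$. Let $N$ be a large enough integer, and let $\rho$ be a rational number with $0<\rho<1/(256\mu)$. There exists $\eps_0>0$ with the following property. Let $p$ be a complex polynomial such that
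$$p(c+\zeta)=l_{c,\mu}(c+\zeta)+e(\zeta),\qquad e(\zeta)=O(\zeta^{N+1}),\qquad \eps\doteq\max_{|\zeta|\leq1}|e(\zeta)|\leq\eps_0.$$
Then $f_p$ has at $(c,c)$ a chart $\Phi$ of order $r$, defined on $\Delta_{1/(16\rho)}$, which satisfies there
$$\Phi(x,y)=\Xi(\rho x,\rho y)+O(\eps).$$
The assignment $p\mapsto\Phi$ commutes with complex conjugation. If $p$ depends affinely on complex parameters, then $\Phi$ depends holomorphically on them. If moreover $\delta$, $\mu$, $c$ and the coefficients of this affine family are computable, then $\Phi$ is a computable function of the point and of the parameters.
\end{proposition}
\begin{proof}
We have $g\doteq\Xi^{-1}\circ f_p\circ\Xi=L+E$, where
$$E(x,y)=\frac{e(x-y)}{\mu-\lambda}\,(\mu,\lambda).$$
Consider the Banach algebra of power series with the norm $\|\sum a_{ij}x^iy^j\|\doteq\sum|a_{ij}|8^{-i-j}$. Let $\mathcal H$ be the space of pairs of such series which contain only monomials of degree greater than $N$, normed by the sum of the two norms. If $N\geq2r$, then
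$$\mathcal H=\mathcal S\oplus\mathcal U\oplus\mathcal R,$$
where $\mathcal S$ corresponds to the monomials $x^iy^j$ with $i<r$, $\mathcal U$ to those with $j<r$, and $\mathcal R$ to those divisible by $x^ry^r$. Let $\pi$ be the projection onto $\mathcal S\oplus\mathcal U$. It has norm one.

The homological operator $\Gamma(\psi)\doteq\psi\circ L-L\circ\psi$ is diagonal in the monomial basis, with entries $\mu^i\lambda^j-\mu$ and $\mu^i\lambda^j-\lambda$. For large $N$ we have
$$\mu^i\lambda^j\leq\mu^r\lambda^{N-r}\leq\lambda/2\ \mbox{ on }\mathcal S,\qquad \mu^i\lambda^j\geq\mu^{N-r}\lambda^r\geq2\mu\ \mbox{ on }\mathcal U.$$
Hence the diagonal operator $\Gamma^{-1}$ is bounded on $\mathcal S\oplus\mathcal U$, with norm at most $2/\lambda$. We look for $\psi=(\psi_1,\psi_2)\in\mathcal S\oplus\mathcal U$ with $\|\psi\|\leq1/4$ such that
\begin{equation}\label{homological}
\psi=\Gamma^{-1}\pi\left(E\circ(\id+\psi)\right).
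\end{equation}
For such $\psi$ the series $h=x-y+\psi_1-\psi_2$ has no constant term, and $\|h\|\leq1/2$. The Taylor coefficients of $e$ are bounded by $\eps$. Thus on the ball $\|h\|\leq1/2$ the mapping $h\mapsto e(h)$ is bounded by $\eps$ and is $4\eps$-Lipschitz, and $E\circ(\id+\psi)\in\mathcal H$. If $\eps_0$ is small, the right hand side of (\ref{homological}) is therefore a contraction of the ball $\|\psi\|\leq1/4$, and its fixed point satisfies $\|\psi\|=O(\eps)$.

Set $\Psi\doteq\id+\psi$. By (\ref{homological}),
$$g\circ\Psi-\Psi\circ L=E\circ\Psi-\Gamma(\psi)=(\id-\pi)(E\circ\Psi)\in\mathcal R,$$
so this difference is $O(|xy|^r)$ on $\Delta_{4\rho}$. If $\eps_0$ is small, the Cauchy estimates show that $\psi$ is $\frac12$-Lipschitz near $\Delta_{1/16}$. Hence $\Psi$ is univalent there, its inverse is $2$-Lipschitz, and $\Psi(\Delta_{1/16})\supset\Delta_{1/32}$. Since $L(\Delta_{4\rho})\subset\Delta_{1/64}$, we may also assume that $g(\Psi(\Delta_{4\rho}))\subset\Delta_{1/32}$. Thus $\Psi^{-1}\circ g\circ\Psi=L+O(|xy|^r)$ on $\Delta_{4\rho}$, and $\Phi(x,y)\doteq\Xi(\Psi(\rho x,\rho y))$ is the required chart.

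The fixed point is unique, which gives the statement on conjugation. It is the uniform limit of the successive approximations, which are holomorphic in the parameters. Finally, (\ref{homological}) expresses each coefficient of $\psi$ as an explicit polynomial in the coefficients of $e$ and in the coefficients of $\psi$ of lower degree. The inequality $\|\psi\|\leq1/4$ bounds the tail of the series on every bidisc smaller than $\Delta_{1/8}$. This gives the statement on computability.
\end{proof}

\section{Prescribing the transitions}\label{global}

We now construct H\'enon maps with two saddles, for which the transitions from one saddle to the other have given jets. The charts in which these jets are read depend on the map, so the problem is not one of interpolation.

\begin{proposition}\label{realization}
Let $\mu_P,\mu_Q>1$ and $r\geq2$. Let $(a_i)_{i\in\mathcal I}$ be finitely many distinct points of $(1/\mu_P,1]$, and let $\mathcal I'\subset\mathcal I$. For $i\in\mathcal I'$ let $X_i(x,y)$ be a real polynomial with $X_i(a_i,0)=0$ and $dX_i(a_i,0)\neq0$.

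Then there is a real polynomial $p$ of degree at least two such that $f=f_p$ has two fixed points $P$, $Q$, with unstable multipliers $\mu_P$, $\mu_Q$ and real charts $\Phi_P$, $\Phi_Q$ of order $r$, which satisfy the following.
\begin{itemize}
\item[i)] For some $n_*\geq1$ the mapping $T_*\doteq\Phi_P^{-1}\circ f^{n_*}\circ\Phi_Q$ is defined near $(1,0)$, and
$$T_*(1+\xi,y)=(\xi,1)+O(|\xi|^{r+1}+|y|).$$
\item[ii)] If $i\in\mathcal I'$, then for some $n_i\geq1$ the mapping $T_i\doteq\Phi_Q^{-1}\circ f^{n_i}\circ\Phi_P$ is defined near $(a_i,0)$. Its second component has modulus less than $2$, and its first component is
$$X_i(x,y)+O\left(|(x-a_i,y)|^{r+1}\right).$$
\item[iii)] If $i\notin\mathcal I'$, then $\Phi_P(a_i,0)\notin K^+$.
\end{itemize}
If $\delta$, $\mu_P$, $\mu_Q$, the points $a_i$ and the coefficients of the polynomials $X_i$ are computable, then $p$, $\Phi_P$ and $\Phi_Q$ can be taken computable.
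\end{proposition}
\begin{proof}
Fix $N$ and $\rho$ such that Proposition \ref{PD} applies to both multipliers. Choose distinct numbers $b_i\in(\delta,1]$, $i\in\mathcal I'$. We call {\sl exits} the points $(a_i,0)$ in the chart of $P$ and the point $(1,0)$ in the chart of $Q$. We call {\sl entries} the point $(0,1)$ in the chart of $P$ and the points $(0,b_i)$ in the chart of $Q$. At each saddle these points lie on distinct orbits of the linear part. We have to join $(1,0)$ to $(0,1)$, and $(a_i,0)$ to $(0,b_i)$ for $i\in\mathcal I'$. We call these pairs {\sl connections}.

\smallskip
{\sl Step 1: a piecewise polynomial model.}
We define a function $p^0$ on a finite union $\mathcal K$ of disjoint closed discs with real centers. Let $c_P\doteq0$, and let $c_Q$ be a large integer. On the discs of radius $R$ centered at $c_P$ and $c_Q$ we set $p^0\doteq l_{c_P,\mu_P}$ and $p^0\doteq l_{c_Q,\mu_Q}$. Here $R\in(1,2)$ is chosen different from all the numbers $\rho a\mu^k$ and $\rho b\lambda^{-k}$, where $k\geq0$, $(a,0)$ is an exit, $(0,b)$ is an entry, and $\mu$, $\lambda$ are the multipliers of the corresponding saddle. As charts for the model we use the affine mappings $\Xi(\rho x,\rho y)$ given by (\ref{affinechart}).

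Under the affine map, the forward orbit of an exit has first coordinates $c+\rho a\mu^k$. Let $z'$ be its first point whose first coordinate is outside the disc. We call this coordinate the {\sl exit site}. It belongs to $(c+R,c+R\mu)$.

The backward orbit of an entry has first coordinates $c-\rho b\lambda^{-k}$. Going backward, let $z''$ be its last point whose first coordinate is inside the disc. The second coordinate of $z''$ is the first coordinate of its preimage, so it belongs to $(c-R/\lambda,c-R)$. We call it the {\sl entry site}. If $c_Q$ is large, the two discs are disjoint, and all the sites are distinct and lie outside them.

Fix a connection, and let $n\geq4$ be the integer given by Lemma \ref{words}. Write $z'=(u_0,u_{-1})$ and $z''=(u_n,u_{n-1})$, so that $u_0$ is the exit site and $u_{n-1}$ is the entry site. Choose further real sites $u_1,\dots,u_{n-2}$ outside the two discs, in such a way that all sites of all connections remain distinct, and set $z_k\doteq(u_k,u_{k-1})$. Given polynomials $q_1,\dots,q_n$, define $p^0$ on a small disc around $u_k$ by
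\begin{equation}\label{pieces}
p^0(u_k+\zeta)\doteq u_{k+1}+\delta u_{k-1}+q_{k+1}(\zeta),\quad 0\leq k\leq n-1.
\end{equation}
Then $f_{p^0}(z_k+w)=z_{k+1}+f_{q_{k+1}}(w)$ for small $w$. Thus, if the values $q_k(0)$ are small, an iterate of $f_{p^0}$ sends a neighborhood of the exit near the entry, and in the affine charts it is equal to
$$\beta\circ f_{q_n}\circ\dots\circ f_{q_1}\circ\alpha.$$
Here $\alpha$ and $\beta$ are real affine isomorphisms which do not depend on the $q_k$, $\alpha$ sends the exit to $0$, and $\beta$ sends $0$ to the entry.

Set $\Theta\doteq\delta^n\det d\alpha\,\det d\beta$. There is a real analytic germ $T$ with constant Jacobian $\Theta$ which sends the exit to the entry and has the form required in i) or ii). In case i) take $T(1+\xi,y)=(\xi,1+\Theta y)$. In case ii) take $T=(X_i,Y)$, where $Y(a_i,0)=b_i$ and $dX_i\wedge dY=\Theta\,dx\wedge dy$. This equation is solved by one integration, in local coordinates of which $X_i$ is the first. We apply Lemma \ref{words} to $\beta^{-1}\circ T\circ\alpha^{-1}$, and insert in (\ref{pieces}) the resulting polynomials, which depend affinely on parameters. We do this for each connection, with independent parameters.

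Finally let $R_1$ be an integer such that the two large discs and all the sites lie in $\{|u|<R_1\}$. If $i\notin\mathcal I'$ and $z'=(u_0,u_{-1})$ corresponds to the exit $(a_i,0)$, set $p^0\doteq3R_1+\delta u_{-1}$ near $u_0$. Then $z'$ is sent to the point $(3R_1,u_0)$ of the open set
$$V\doteq\{(u,v):|u|>\max(|v|,2R_1)\}.$$
We take the small discs pairwise disjoint, disjoint from the large ones, and contained in $\{|u|<R_1\}$. We have obtained a family $p^0_\theta=p^0_0+\sum_\nu\theta_\nu p^\nu$ of functions which are holomorphic near $\mathcal K$ and real on the real axis. The functions $p^\nu$ vanish on the two large discs.

\smallskip
{\sl Step 2: transversality.}
Condition i) prescribes the $r$-jet of the curve $\xi\mapsto T_*(1+\xi,0)$, and condition ii) prescribes the $r$-jet of the first component of $T_i$. Let $\mathcal E^0(\theta)\in\C^d$ be the list of the differences between the Taylor coefficients of these jets, computed for $p^0_\theta$, and their prescribed values. The mapping $\mathcal E^0$ is holomorphic near $0$, and $\mathcal E^0(0)=0$. We claim that $d\mathcal E^0(0)$ is onto.

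The transition of a connection depends only on the parameters of that connection, so we may consider one connection at a time. Let $T$ now denote its transition for $\theta=0$. By Lemma \ref{words}, the first order variations of $T$ are all the mappings $dT\cdot W$, where $W$ is a divergence-free polynomial vector field of degree at most $r$.

In case i), the field $W=(F_1(\xi),F_2(\xi)-yF_1'(\xi))$ is divergence-free, and its restriction to $\{y=0\}$ is an arbitrary pair of polynomials of degree at most $r$. Since $dT$ is invertible, the $r$-jet of $dT\cdot W$ along $\{y=0\}$ is arbitrary.

In case ii), let $F$ be the first component of $T$. For a germ $H$ let $W_H\doteq(\partial_yH,-\partial_xH)$. Then $dF(W_H)=-dH(W_F)$. Since $W_F$ does not vanish at the exit, this is an arbitrary germ for a suitable $H$. The Taylor polynomial of degree $r$ of $W_H$ is still divergence-free, and it gives the same $r$-jet. This proves the claim.

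Setting some of the parameters equal to zero, we may assume that $\theta\in\C^d$ and that $d\mathcal E^0(0)$ is invertible. From now on $\theta$ varies in a small closed polydisc $\mathcal T$ centered at the origin.

\smallskip
{\sl Step 3: approximation.}
Set $\omega(u)\doteq(u-c_P)^{N+1}(u-c_Q)^{N+1}$. Let $h$ be the Hermite polynomial which agrees up to order $N$ with $l_{c_P,\mu_P}$ at $c_P$ and with $l_{c_Q,\mu_Q}$ at $c_Q$. The functions $(p^0_0-h)/\omega$ and $p^\nu/\omega$ are holomorphic near $\mathcal K$ and real on the real axis, and $\C\setminus\mathcal K$ is connected. By Runge's theorem and symmetrization, they are uniform limits on $\mathcal K$ of polynomials with rational coefficients. Choose such approximations $S_0,S_\nu\in\Q[u]$, and set
$$p_\theta(u)\doteq h(u)+\omega(u)\Big(S_0(u)+\sum_\nu\theta_\nu S_\nu(u)+(u/R_1)^D\Big).$$
Given $\eps>0$, we choose first $S_0$ and the $S_\nu$, and then a large integer $D$, so that for all $\theta\in\mathcal T$
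$$|p_\theta-p^0_\theta|\leq\eps\ \mbox{ on }\mathcal K,\qquad |p_\theta(u)|\geq3|u|\ \mbox{ for }|u|\geq2R_1,$$
and $\deg p_\theta\geq2$. By the second inequality $f_{p_\theta}$ sends $V$ into itself and at least doubles $|u|$ there. Hence $V\cap K^+=\varnothing$.

For small $\eps$, Proposition \ref{PD} gives charts of order $r$ for $f_{p_\theta}$ at $P\doteq(c_P,c_P)$ and $Q\doteq(c_Q,c_Q)$. They are holomorphic in $\theta$ and $O(\eps)$-close to the affine charts. In Step 1 we used finitely many orbit segments, and we evaluated $p^0$ only at interior points of $\mathcal K$. Therefore, if $\mathcal T$ was chosen small enough, the transitions of $f_{p_\theta}$ are defined on fixed neighborhoods of the exits. As $\eps\to0$ they converge there to the transitions of the model, uniformly in $\theta$. In particular iii) and the bound on the second component in ii) hold for small $\eps$.

Define $\mathcal E(\theta)$ in the same way as $\mathcal E^0(\theta)$, using $f_{p_\theta}$ and its charts. By the Cauchy estimates $\mathcal E\to\mathcal E^0$ in the $C^1$ topology near the origin, as $\eps\to0$. Since $0$ is a nondegenerate zero of $\mathcal E^0$, for small $\eps$ the mapping $\mathcal E$ has exactly one zero $\theta^*$ in a fixed small polydisc centered at the origin. We have $\mathcal E(\bar\theta)=\overline{\mathcal E(\theta)}$, so $\theta^*$ is real. The polynomial $p\doteq p_{\theta^*}$ satisfies i), ii) and iii).

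Assume now that the data are computable. Then the coefficients of $h$ are computable, and the other polynomials which define $p_\theta$ have rational coefficients. The model enters the definition of $\mathcal E$ only through finitely many integers and rational numbers. By Proposition \ref{PD} and Lemma \ref{computable}, the mapping $\mathcal E$ is computable, and so is its isolated zero $\theta^*$. Hence $p$ and the two charts are computable.
\end{proof}

\section{Running a program}\label{running}

It is convenient to describe programs by congruences, and to allow two different ways of stopping.

\begin{definition}\label{system}
A {\sl Conway system} consists of an integer $\ell\geq2$, a partition
$$\{0,\dots,\ell-1\}=I\sqcup I_\infty\sqcup I_J,$$
and, for each $i\in I$, a positive rational number $\alpha_i$ such that $\alpha_i\ell$ and $\alpha_ii$ are integers. The {\sl residue} of a positive integer is its remainder modulo $\ell$. If $n$ has residue $i\in I$, we set $g(n)\doteq\alpha_in$. We say that $n$ {\sl runs forever} if all the iterates $g^j(n)$ are defined. Otherwise $n$ {\sl stops in $I_\infty$} or {\sl stops in $I_J$}, according to the residue of its last iterate.
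\end{definition}

Fix a Conway system. The H\'enon map will not apply $g$, but
$$G(s)\doteq A\,g(s),\qquad A\doteq\ell+1.$$
Since $A\equiv1$ modulo $\ell$, for every $e\geq0$ the iterates $G^j(A^en)$ and $g^j(n)$ are defined for the same values of $j$, and
\begin{equation}\label{garbage}
G^j(A^en)=A^{e+j}g^j(n)\equiv g^j(n)\pmod\ell.
\end{equation}
Hence the outcome of the computation does not change if we replace $g$ by $G$, or $n$ by $A^en$. Moreover $\alpha_i\geq1/\ell$, so there is an integer $\kappa\geq2$ such that
\begin{equation}\label{growth}
s<G(s)\leq\kappa s
\end{equation}
whenever $G(s)$ is defined. Set
$$B\doteq(A+1)\kappa+1,\qquad r\doteq B\kappa+1.$$

We apply Proposition \ref{realization} with
$$\mu_P\doteq\delta^{-\ell},\qquad\mu_Q\doteq\delta^{-1/r},\qquad a_i\doteq\delta^i\quad(0\leq i<\ell),\qquad\mathcal I'\doteq I\cup I_J.$$
The stable multipliers are $\delta^A$ at $P$ and $\delta^{1+1/r}$ at $Q$. To define the polynomials $X_i$, write $w\doteq x/a_i-1$. For $i\in I_J$ set $X_i\doteq w$. For $i\in I$ set
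\begin{equation}\label{instruction}
X_i\doteq y\left(1+c_iy^{k_i}+c_i^{A+1}\delta^{-Ai}\,y^{(A+1)k_i-\ell}\,w\right),\qquad k_i\doteq\alpha_i\ell,\quad c_i\doteq\delta^{A\alpha_ii}.
\end{equation}
The exponents of $y$ in the parenthesis are positive integers, so $X_i$ is a polynomial with $X_i(a_i,0)=0$ and $dX_i(a_i,0)=dy$. In the rest of this section $f$ is the resulting H\'enon map.

\begin{definition}
For a large integer $s$, the {\sl box of index $s$} is the mapping
$$\chi_s(z,\zeta)\doteq\Phi_P\left(t+t^{A+1}z,\ 1+t^B\zeta\right),\qquad t\doteq\delta^s,\quad(z,\zeta)\in\Delta_2.$$
\end{definition}

The next lemma shows that one turn around $P$ and $Q$ performs one step of the computation.

\begin{lemma}\label{step}
There exist $C>0$, $s_1\geq1$ and a compact set $Z\subset\C^2$ with the following properties. Let $s\geq s_1$ have residue $i$.
\begin{itemize}
\item[a)] If $i\in I$, there are an integer $n\geq1$ and a holomorphic mapping $F_s$ such that on $\Delta_1$
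$$f^n\circ\chi_s=\chi_{G(s)}\circ F_s,\qquad|F_s(z,\zeta)-(z,0)|\leq C\delta^s.$$
Moreover $f^k(\chi_s(\Delta_1))\subset Z$ for $0\leq k\leq n$.
\item[b)] If $i\in I_\infty$, then $\chi_s(\Delta_1)\cap K^+=\varnothing$.
\item[c)] If $i\in I_J$, there are an integer $n\geq1$ and holomorphic functions $\varphi_s$, $Y_s$ such that on $\Delta_1$
$$f^n\circ\chi_s=\Phi_Q(\delta^{As}\varphi_s,Y_s),\qquad|\varphi_s(z,\zeta)-z|\leq C\delta^s,\qquad|Y_s|<2.$$
\item[d)] There is a holomorphic mapping $\gamma_s$ such that for $|z|\leq1$
$$\chi_s(\gamma_s(z))\in W^u(Q),\qquad|\gamma_s(z)-(z,0)|\leq C\delta^s.$$
\end{itemize}
\end{lemma}
\begin{proof}
All the estimates below hold for large $s$, uniformly on $\Delta_1$. Write $s=\ell m+i$, and set $t\doteq\delta^s$ and $\tau\doteq\delta^{Am}$. For large $s$ we have $s\leq Am\leq2s$, that is
$$t^2\leq\tau\leq t.$$
Notice also that $r-1\geq B\geq A+1$.

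By Lemma \ref{passage}, $f^m(\chi_s(z,\zeta))=\Phi_P(a_i(1+w),y)$, where
\begin{equation}\label{exit}
w=t^Az+O(t^{r-1}),\qquad y=\tau\left(1+O(t^B)\right).
\end{equation}
In particular this point is $O(t)$-close to $\Phi_P(a_i,0)$. Since $K^+$ is closed, b) follows from Proposition \ref{realization} iii).

If $i\in I\cup I_J$, the transition $T_i$ sends $(a_i(1+w),y)$ to a point $(X,Y)$ with $X=X_i+O(t^{r+1})$ and $|Y|<2$. For $i\in I_J$ this gives $X=t^A(z+O(t))$, which is c).

Assume now that $i\in I$, and set $t'\doteq\delta^{G(s)}$. By (\ref{growth}) we have $t^\kappa\leq t'\leq t$. Since $G(s)=Ak_im+A\alpha_ii$ and $As=A\ell m+Ai$, we have
$$t'=c_i\tau^{k_i},\qquad t^A=\delta^{Ai}\tau^\ell,$$
and therefore
$$c_i^{A+1}\delta^{-Ai}\,\tau^{(A+1)k_i-\ell}\,t^A=(t')^{A+1}.$$
We insert (\ref{exit}) in (\ref{instruction}) and use $t^{r+1}/\tau\leq t^{r-1}\leq t^B$. This gives
$$\frac X\tau=1+t'+(t')^{A+1}z+O(t^B).$$
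Next we apply Lemma \ref{passage} at $Q$, for $rAm$ iterates. Over this time the linear part multiplies the first coordinate by $1/\tau$ and the second by $\tau^{r+1}$. The relative error is $O(|X|^{r-1})=O(t^B)$. Thus we reach a point $\Phi_Q(1+\xi,y')$ with
$$\xi=t'+(t')^{A+1}z+O(t^B),\qquad y'=O(t^{r+1}).$$
Since $\xi=O(t)$, Proposition \ref{realization} i) gives
$$T_*(1+\xi,y')=\left(t'+(t')^{A+1}z+O(t^B),\ 1+O(t^{r+1})\right).$$
In the coordinates of the box of index $G(s)$ this is the point
$$F_s(z,\zeta)=\left(z+O\big(t^B/(t')^{A+1}\big),\ O\big(t^{r+1}/(t')^B\big)\right).$$
Both errors are $O(t)$, because $t'\geq t^\kappa$, $B=(A+1)\kappa+1$ and $r+1>B\kappa+1$. Every point of the orbit segment lies in $\Phi_P(\Delta_4)\cup\Phi_Q(\Delta_4)$, or in its image under an iterate of order at most $\max(n_*,\max_in_i)$. Let $Z$ be the union of these compact sets. This proves a).

For d), the points $\Phi_P(T_*(1+t+t^{A+1}z,0))$ belong to $W^u(Q)$. By Proposition \ref{realization} i), their coordinates in the box of index $s$ are $(z,0)+O(t^{r+1-B})$.
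\end{proof}

By (\ref{growth}) the index increases at each step, so the errors made along a computation are summable.

\begin{proposition}\label{outcome}
There exists $s_0$ such that the following holds for all $s\geq s_0$.
\begin{itemize}
\item[i)] If $s$ runs forever, then the forward orbit of $\chi_s(\Delta_{3/4})$ stays in $Z$, the set $\chi_s(\Int\Delta_{3/4})$ is contained in a wandering Fatou component, and $\chi_s(\Delta_{1/2})$ meets $K$.
\item[ii)] If $s$ stops in $I_\infty$, then $\chi_s(\Delta_{3/4})$ is disjoint from $K^+$.
\item[iii)] If $s$ stops in $I_J$, then $\chi_s(\Delta_{1/2})$ meets $J^*$.
\end{itemize}
\end{proposition}
\begin{proof}
Choose $s_0\geq s_1$ such that $2C\delta^{s_0}/(1-\delta)<1/8$. Since $G^j(s)\geq s+j$, we have
\begin{equation}\label{drift}
C\delta^s+\sum_jC\delta^{G^j(s)}<\frac18,
\end{equation}
where the sum runs over all $j\geq0$ for which $G^j(s)$ is defined. Start from a point of $\Delta_{3/4}$, and apply successively the mappings $F_s,F_{G(s)},\dots$ of Lemma \ref{step}. By (\ref{drift}) and induction, the first coordinate moves in total by less than $1/8$, and after the first step the second coordinate is smaller than $1/8$. So the point stays in $\Delta_1$, and Lemma \ref{step} applies as long as the computation lasts. Part ii) now follows from Lemma \ref{step} b).

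Assume that $s$ runs forever. Then the forward orbit of $\chi_s(\Delta_{3/4})$ stays in $Z$, and $\chi_s(\Int\Delta_{3/4})$ lies in a Fatou component $U$. The point $\chi_s(\gamma_s(0))$ belongs to $\chi_s(\Delta_{1/2})$ and to $K^+\cap W^u(Q)\subset K$.

We show that $U$ is wandering. Some residue $i$ occurs infinitely often along the computation. By (\ref{exit}), a sequence of iterates $(f^{m_j})$ converges on $\chi_s(\Delta_{3/4})$ to the constant $a\doteq\Phi_P(a_i,0)$. By Vitali's theorem it converges to $a$ on all of $U$. If $f^k(U)=U$ for some $k\geq1$, then for $z\in U$ we get
$$f^k(a)=\lim_{j\to\infty}f^{m_j}(f^k(z))=a.$$
This is impossible, because $a\in W^u(P)\setminus\{P\}$. Since $f$ is invertible, the components $f^k(U)$ are pairwise distinct. This proves i).

Assume finally that $s$ stops in $I_J$, and let $s'=G^j(s)$ be its last iterate. For $|z|\leq1/4$ we have $\gamma_s(z)\in\Delta_{1/2}$, and we can define
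$$\varphi(z)\doteq\varphi_{s'}\circ F_{G^{j-1}(s)}\circ\dots\circ F_s\circ\gamma_s(z).$$
By (\ref{drift}) we have $|\varphi(z)-z|<1/8$. By Rouch\'e's theorem $\varphi$ has exactly one zero $z_0$ in the disc $|z|<1/4$, and this zero is simple. By Lemma \ref{step} c), an iterate of the curve $\chi_s\circ\gamma_s$, which lies in $W^u(Q)$, crosses $\Phi_Q(\Delta_4\cap\{x=0\})\subset W^s(Q)$ transversally at the parameter $z_0$. Thus $\chi_s(\gamma_s(z_0))$ is a point of transverse intersection of $W^u(Q)$ and $W^s(Q)$. By the Birkhoff--Smale theorem \cite[Theorem 6.5.5]{KH} it lies in the closure of the set of saddle periodic points. This proves iii).
\end{proof}

\section{Non-computability}\label{conclusion}

We can now prove the two theorems stated in the introduction. Let $\delta$ be computable. Then all the data to which we applied Proposition \ref{realization} are computable, so the coefficients of $f$ and the chart $\Phi_P$ are computable. Hence $\chi_s$ is computable, uniformly in $s$.

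The boxes shrink to the point $\Phi_P(0,1)$ as $s\to\infty$, and $\Phi_P^{-1}$ is Lipschitz near this point. Since $B\geq A+1$, after enlarging $s_0$ we find a rational number $\sigma>0$ such that
\begin{equation}\label{gap}
\dist\left(\chi_s(\Delta_{1/2}),\ \C^2\setminus\chi_s(\Int\Delta_{3/4})\right)\geq\sigma\delta^{Bs},\quad s\geq s_0.
\end{equation}
We also fix an integer $e$ such that $A^e\geq s_0$.

A Fractran program defines a Conway system as follows. Let $\ell\geq2$ be a common multiple of the denominators. The first fraction which applies to $n$ depends only on the residue $i$ of $n$. Let $I$ be the set of residues for which there is such a fraction, and let $\alpha_i$ be this fraction. The remaining residues can be divided between $I_\infty$ and $I_J$ at will.

\begin{proof}[Proof of Theorem \ref{main}]
Consider the program given by Theorem \ref{conway}. Let $b$ be a prime which divides none of its numerators and denominators. Multiplying the input by $b$ does not change the sequence of fractions which are applied. Hence no algorithm decides, for $n$ prime to $b$, whether the program started at $n$ stops.

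Choose $\ell$ divisible by $b$. Put a residue outside $I$ in $I_J$ if it is divisible by $b$, and in $I_\infty$ otherwise. Let $f$ be the H\'enon map associated with this system in Section \ref{running}. Let $n$ be prime to $b$. By (\ref{garbage}), if the program started at $n$ does not stop, then both $A^en$ and $A^ebn$ run forever. If it stops, then $A^en$ stops in $I_\infty$ and $A^ebn$ stops in $I_J$.

Let $S$ be one of the five sets, and assume by contradiction that $S$ is computable. By Lemma \ref{computable} the number
$$d_s\doteq\min\{\dist(\chi_s(z,\zeta),S):(z,\zeta)\in\Delta_{1/2}\}$$
can be computed from $s$ with any required precision.

Suppose that $S$ is $K$ or $K^+$, and set $s\doteq A^en$. If the program does not stop, then $d_s=0$ by Proposition \ref{outcome} i). If it stops, then $d_s\geq\sigma\delta^{Bs}$ by Proposition \ref{outcome} ii) and (\ref{gap}).

Suppose that $S$ is $J^*$, $J$ or $J^+$, so that $J^*\subset S\subset J^+$, and set $s\doteq A^ebn$. If the program stops, then $d_s=0$ by Proposition \ref{outcome} iii). If it does not stop, then $\chi_s(\Int\Delta_{3/4})\subset\Int K^+$ is disjoint from $S$, and $d_s\geq\sigma\delta^{Bs}$ by (\ref{gap}).

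In both cases, computing $d_s$ with an error smaller than $\sigma\delta^{Bs}/3$ decides whether the program started at $n$ stops. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{simulation}]
Consider the Conway system defined by the program, with $I_J=\varnothing$. For $n\geq1$ set $s\doteq A^en$, and let $B_n$ be the open ball with center $\chi_s(0,0)$ and radius $\sigma\delta^{Bs}$. The center is real, because $\Phi_P$ is real. By (\ref{gap}) we have $B_n\subset\chi_s(\Int\Delta_{3/4})\subset Z$. The conclusion follows from (\ref{garbage}) and from parts i) and ii) of Proposition \ref{outcome}.
\end{proof}

\begin{remark}
Exchanging the two coordinates conjugates $f_p^{-1}$ to a H\'enon map with Jacobian $1/\delta$. Hence $K$, $J$ and $J^*$ can be non-computable for every computable positive Jacobian different from $1$.
\end{remark}

\appendix

\section{Auxiliary lemmas}

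We collect here two tools used above. The first is a version with parameters of the realization of volume preserving jets by shears, which goes back to Anders\'en \cite{Andersen}. Compositions of H\'enon maps are used in a similar way by Turaev \cite{Turaev}.

\begin{lemma}\label{words}
Let $r\geq1$. There exist an integer $n\geq4$ and a basis $W_1,\dots,W_M$ of the space of real divergence-free polynomial vector fields of degree at most $r$ on $\R^2$, with the following property. Let $T\colon(\R^2,0)\to(\R^2,0)$ be a real analytic germ with constant Jacobian $\delta^n$. Then there are real polynomials $q_{1,\theta},\dots,q_{n,\theta}$, depending affinely on $\theta\in\R^M$, such that $q_{k,0}(0)=0$ for all $k$, and $T_\theta\doteq f_{q_{n,\theta}}\circ\dots\circ f_{q_{1,\theta}}$ satisfies
$$T_0(z)=T(z)+O(|z|^{r+1}),\qquad\frac{\partial T_\theta}{\partial\theta_\nu}\Big|_{\theta=0}=dT_0\cdot W_\nu,\quad1\leq\nu\leq M.$$
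\end{lemma}
\begin{proof}
We call {\sl shear} a mapping of the form $(u,v+q(u))$ or $(u+q(v),v)$, where $q$ is a real polynomial. Every element of $\SL_2(\R)$ is a product of four linear shears.

A divergence-free field which is homogeneous of degree $k$ is the Hamiltonian field of a homogeneous polynomial of degree $k+1$, and such polynomials are spanned by powers of linear forms. Hence we can choose a basis $(W_\nu)$ whose elements are images of the fields $u^k\partial_v$, $0\leq k\leq r$, under elements of $\SL_2(\R)$. The time-$t$ map $\exp(tW_\nu)$ is conjugate to $(u,v+tu^k)$ by an element of $\SL_2(\R)$. So it is a product of nine shears, eight of which are linear and do not depend on $t$. Set $m\doteq4+18M$ and $n\doteq2m$.

The germ $S\doteq\delta^{-m}T$ has Jacobian $1$. We construct products of shears $S_1,\dots,S_r$ such that $S_k=S+O(|z|^{k+1})$. Set $S_1\doteq dS(0)$. If $k\geq2$ and $S_{k-1}$ is given, then
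$$S_{k-1}^{-1}\circ S=\id+W+O(|z|^{k+1}),$$
where $W$ is homogeneous of degree $k$. The left hand side has Jacobian $1$, so $W$ is divergence-free. Write $W=\sum t_\nu W_\nu$ in terms of the basis elements of degree $k$, and let $S_k$ be $S_{k-1}$ precomposed with the corresponding mappings $\exp(t_\nu W_\nu)$. Then $S_r$ is a product of at most $4+9M$ shears which fix the origin. Adding trivial factors if needed, we see that
$$T_\theta\doteq\delta^m\,S_r\circ\exp(\theta_1W_1)\circ\dots\circ\exp(\theta_MW_M)$$
is $\delta^m$ times a product of $m$ shears. Their polynomials are affine in $\theta$, and vanish at the origin when $\theta=0$. The family $T_\theta$ has the required jet and the required derivatives.

Since $m$ is even, $\delta^m=(-\delta)^m$. Conjugating a shear by a scalar gives a shear, and changes its polynomial linearly. Thus $T_\theta$ is a product of $m$ mappings of the form $-\delta\Sigma$, where $\Sigma$ is a shear. Each of them is a product of two mappings $f_q$, because
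\begin{align*}
f_0\circ f_q(u,v)&=-\delta\left(u,\ v-q(u)/\delta\right),\\
f_q\circ f_0(u,v)&=-\delta\left(u-q(-\delta v)/\delta,\ v\right).\qedhere
\end{align*}
\end{proof}

The second lemma lists standard facts of computable analysis, for which we refer to \cite{PR}\cite{Weihrauch}.

\begin{lemma}\label{computable}
\leavevmode
\begin{itemize}
\item[a)] Compositions, derivatives and local inverses of computable holomorphic mappings, possibly depending on parameters, are computable on closed rational polydiscs contained in their open domains.
\item[b)] The minimum of a computable real function on a closed rational polydisc is computable, uniformly along a computable sequence of functions.
\item[c)] An isolated zero of a computable mapping is computable.
\end{itemize}
\end{lemma}

\end{document}
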